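\documentclass[a4paper,11pt,fleqn]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{enumerate,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HDC}{H_{\mathrm{DC}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\out}{\mathrm{o}}
\newcommand{\inn}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{Essential self-adjointness\\ of the two-body Dirac operator\\ with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract} We consider two Dirac particles with interaction $\gamma/|x-y|$. In a bounded external field, the Hamiltonian is essentially self-adjoint if and only if $|\gamma|\le\sqrt3$. It has a self-adjoint extension with finite potential energy at bounded total momentum if and only if $|\gamma|<2$, and this extension is unique. For weaker power singularities, essential self-adjointness holds at every coupling. We also prove essential self-adjointness in the Coulomb field of a point nucleus when both coupling constants are small.
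\end{abstract}

\section{Introduction}

The one-particle Dirac operator with potential $\nu/|x|$ is essentially self-adjoint precisely for $|\nu|\le\sqrt3/2$. For $|\nu|<1$, finite potential energy singles out one of its self-adjoint extensions (see \cite{Wu}, \cite{Ne}, and the survey \cite{Ga}).

Much less is known for two particles, unless one projects onto positive energies. The unprojected operator is a standard model in relativistic quantum chemistry. Its self-adjointness for a helium-like ion is one of the open problems collected by Derezi\'nski \cite{De}.

We are aware of two mathematical approaches. Okaji, Kalf and Yamada \cite{OKY} state essential self-adjointness for subcritical point nuclei and any strength of the interaction. Deckert and Oelker \cite{DO} pointed out a gap in that proof. For bounded external fields and $|\gamma|<2/\pi$, they construct a self-adjoint extension and characterize it among the extensions that split into a relative and a center-of-mass part; see also \cite{Oe}. We comment on both articles in Appendix~\ref{app:comment}. The radial equations at zero total momentum are known from the physics literature on bound states \cite{SSM}, \cite{DD}, where $2$ appears as the critical coupling for total angular momentum zero.

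In this article, we determine the exact ranges of couplings in the setting of \cite{DO}, without the splitting assumption. We then add a point nucleus and solve the self-adjointness problem of \cite{De} for small couplings.

The difficulty is that the free operator is not elliptic. Two particles with energies of opposite sign can travel side by side for a long time, so the interaction is not a small perturbation for any $\gamma\neq0$. With a nucleus, one must also control the collision of all three bodies. We do so by positive commutators in the spirit of Kato \cite{Ka} and Mourre \cite{Mo}, together with Bony's paraproduct decomposition \cite{Bo}. The final step follows the ideas of the commutator theorem \cite{FL} and of W\"ust's cut-off method \cite{Wu}.

\section{Main results and strategy of proof}

We work in $\mathcal H_2=L^2(\R^6;\C^{16})$, with scalar product antilinear in the first argument. Let $p_1=-i\nabla_x$ and $p_2=-i\nabla_y$, and let $\alpha^{(j)},\beta^{(j)}$ be the Dirac matrices of particle $j$. We study
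\begin{align}
\HDC:=H_0+m_1\beta^{(1)}+m_2\beta^{(2)}+V_{\mathrm{ext}}-ZU+W ,
\end{align}
where $V_{\mathrm{ext}}$ is any bounded self-adjoint operator and
\begin{align}
H_0:=\alpha^{(1)}\cdot p_1+\alpha^{(2)}\cdot p_2,\qquad U:=\frac1{|x|}+\frac1{|y|},\qquad W:=\frac{\gamma}{|x-y|^\kappa},
\end{align}
with $Z,\gamma\in\R$ and $0<\kappa\le1$. The domain is $\D_0:=C_c^\infty(\{x\ne y\};\C^{16})$. By Hardy's inequality, every dense subspace of $H^1(\R^6;\C^{16})$ gives the same closure. This covers $\D_0$ and the domain used in \cite{DO}. We denote the total momentum by $P:=p_1+p_2$.

\begin{theorem}\label{thm:1}
Let $Z=0$, $\gamma\neq0$ and $0<\kappa\le1$.
\begin{enumerate}[a)]
\item $\HDC$ is essentially self-adjoint if and only if $\kappa<1$ or $|\gamma|\le\sqrt3$.
\item There is a self-adjoint extension $\tilde H$ of $\HDC$ with
\begin{align}\label{eq:crit}
\big\||W|^{1/2}\,1_{\{|P|\le N\}}\psi\big\|<\infty\qquad\text{for all }\psi\in\D(\tilde H),\ N>0
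\end{align}
if and only if $\kappa<1$ or $|\gamma|<2$. In that case it is unique.
\item The cut-off in \eqref{eq:crit} is necessary: no self-adjoint extension of $\HDC$ has its domain contained in $\D(|W|^{1/2})$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:2}
Let $\kappa=1$.
\begin{enumerate}[a)]
\item There is an absolute constant $\varepsilon_0>0$ such that $\HDC$ is essentially self-adjoint whenever $|Z|\le\varepsilon_0$ and $|\gamma|\le\varepsilon_0$.
\item If $|Z|>\sqrt3/2$ or $|\gamma|>\sqrt3$, then $\HDC$ is not essentially self-adjoint.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[a)]
\item Throughout the range of couplings treated in \cite{DO}, the extension constructed there is therefore the closure of $\HDC$.
\item If $\HDC$ commutes with the exchange of the particles, essential self-adjointness passes to the antisymmetric subspace. Theorem~\ref{thm:2} thus covers the helium-like ion of any fixed nuclear charge number, once the fine-structure constant is small enough.
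\item Theorem~\ref{thm:2} falls short of the complete answer. We expect essential self-adjointness on the whole rectangle $|Z|\le\sqrt3/2$, $|\gamma|\le\sqrt3$, but cannot prove it. We have not computed $\varepsilon_0$, and make no claim for a point nucleus at the physical value $\gamma\approx1/137$.
\end{enumerate}
\end{remark}

\paragraph{Article outline and strategy of proof}
In Section~\ref{sec:def}, we reduce the relative Hamiltonian to radial systems. We analyze these in Section~\ref{sec:rel} and deduce Theorem~\ref{thm:1} and Theorem~\ref{thm:2}b) in Section~\ref{sec:crit}.

The remaining sections prove Theorem~\ref{thm:2}a). The tools are collected in Section~\ref{sec:tools}. The main step, in Section~\ref{sec:comm}, is a commutator estimate for $H_0+W$ that is uniform as $\gamma\to0$. It is motivated by three quantities that are monotone along classical trajectories of zero energy, in the coordinates $r=x-y$ and $p=(p_1-p_2)/2$:
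\begin{itemize}
\item The particles separate along $\pm P$, so they pass only once through the region $|r|\lesssim\gamma/|P|$ where the interaction is strong (Lemma~\ref{lem:Y}).
\item During this passage, $r\cdot p$ increases (Lemma~\ref{lem:Z}).
\item Inside that region the pair drifts along $-P$, and outside it each particle moves on an almost straight line (Lemma~\ref{lem:X}).
\end{itemize}
Together they limit the time spent near the nucleus. In Section~\ref{sec:nucleus}, we use this to show that half a derivative in the center of mass survives the nuclear potential, which gives essential self-adjointness.

\section{Proofs}

\subsection{Definitions and preliminary results}\label{sec:def}

Bounded self-adjoint terms affect none of the claims, so we set $m_1=m_2=0$ and $V_{\mathrm{ext}}=0$. Let $R=(x+y)/2$ and $r=x-y$, with momenta $P$ and $p$. Then
\begin{align}
H_0=M^+\cdot P+M^-\cdot p,\qquad M^+:=\tfrac12(\alpha^{(1)}+\alpha^{(2)}),\quad M^-:=\alpha^{(1)}-\alpha^{(2)} .
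\end{align}
Let $H_\gamma:=H_0+W$ on $\D_0$, and let $h:=M^-\cdot p+W$ on $C_c^\infty(\R^3\setminus\{0\};\C^{16})$. After a Fourier transform in $R$,
\begin{align}\label{eq:fiber}
H_\gamma^*=\int^\oplus(h^*+M^+\cdot P)\,\mathrm dP .
\end{align}
The inclusion $\supset$ is immediate. For $\subset$, test with products $b(R)\xi(r)$, where $\xi$ runs through a countable dense set of test functions.

We put $t=|r|$, $\nu=\gamma/2$ and $q=\nu t^{-\kappa}$.

\begin{lemma}\label{lem:radial}
The operator $h/2$ is unitarily equivalent to an orthogonal sum of copies of multiplication by $q$ and of the operators
\begin{align}\label{eq:tau}
\tau f=\Big(f_2'+\frac{\epsilon f_2-\ell f_3}{t}+qf_1,\ \ -f_1'+\frac{\epsilon f_1}{t}+qf_2,\ \ -\frac{\ell f_1}{t}+qf_3\Big)
\end{align}
on $C_c^\infty(0,\infty)^3$, in the sense that closures and adjoints decompose accordingly. Here $\ell=\sqrt{l(l+1)}$, and either $\epsilon=1$, $l\ge0$, or $\epsilon=0$, $l\ge1$. The component $f_3$ is absent for $l=0$. Each $\tau$ occurs with finite, nonzero multiplicity.
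\end{lemma}

\begin{proof}
In the chiral representation, $M^-\cdot p$ is the sum of the four operators $\pm(\sigma^{(1)}\mp\sigma^{(2)})\cdot p$, with independent signs, acting on $\C^2\otimes\C^2$. The reflection $r\mapsto-r$ removes the overall sign. Identify $a\otimes b$ with the matrix $ab^\top\sigma_2$, and write a general matrix as $u+A\cdot\sigma$. Then $\sigma^{(1)}$ and $-\sigma^{(2)}$ become left and right multiplication by $\sigma$. Hence
\begin{align}
(\sigma^{(1)}-\sigma^{(2)})\cdot p\,(u,A)&=2(p\cdot A,\,pu),\label{eq:acoustic}\\
(\sigma^{(1)}+\sigma^{(2)})\cdot p\,(u,A)&=2(0,\,\curl A).\label{eq:curl}
\end{align}
Let $Y$ be a normalized spherical harmonic of degree $l$, and set $Y_0=Yr/t$, $Y_1=t\nabla Y/\ell$ and $Y_2=(r/t)\times Y_1$. The last two are absent for $l=0$.

In \eqref{eq:acoustic}, the substitution $u=f_1Y/t$, $A=i(f_2Y_0+f_3Y_1)/t$ gives \eqref{eq:tau} with $\epsilon=1$. In \eqref{eq:curl}, the substitution $A=(f_1Y_2+f_2Y_1+f_3Y_0)/t$ with $l\ge1$ gives \eqref{eq:tau} with $\epsilon=0$. All remaining components are annihilated by $M^-\cdot p$. The projections onto these subspaces preserve test functions, so closures and adjoints decompose.
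\end{proof}

\subsection{The relative Hamiltonian}\label{sec:rel}

Let $h_\star$ be the restriction of $h^*$ to $\D(h^*)\cap\D(|W|^{1/2})$.

\begin{proposition}\label{prop:rel}
Let $\gamma\neq0$.
\begin{enumerate}[a)]
\item $h$ is essentially self-adjoint if and only if $\kappa<1$ or $|\gamma|\le\sqrt3$.
\item If $\kappa<1$ or $|\gamma|<2$, then $h_\star$ is self-adjoint. Otherwise there is a $\xi\in\D(h_\star^*)\setminus\D(|W|^{1/2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: essentially self-adjoint blocks.} Let $f\in L^2$ solve $\tau f=zf$ with $z=\pm i$. Then $f_3=\ell f_1/(t(q-z))$. With $\vartheta=(1-\kappa)/2$, the vector $g=(f_1,t^{2\vartheta}f_2)$ satisfies, for some $c>0$,
\begin{align}
tg'=(B+O(t^c))g\quad(t\to0),\qquad B=\begin{pmatrix}\epsilon&\nu\\ \ell^2/\nu-\delta_{\kappa1}\nu&2\vartheta-\epsilon\end{pmatrix}.
\end{align}
The eigenvalues of $B$ are $\vartheta\pm s$, where $s^2=(\epsilon-\vartheta)^2+\ell^2-\delta_{\kappa1}\nu^2$.

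Suppose $s>0$ and $\vartheta+s\ge1/2$. By Levinson's theorem \cite[Chapter~3, Theorem~8.1]{CL}, there is a basis of solutions $g=t^{\vartheta\pm s}(v_\pm+o(1))$, where $v_\pm=(\nu,\vartheta\pm s-\epsilon)$ are the eigenvectors. The second entry of $v_-$ is nonzero, so the corresponding solution has $|f_2|\asymp t^{-\vartheta-s}\notin L^2$. Hence $f$ is a multiple of the other solution, and $\bar f_1f_2=O(t^{2s})$. Since $(\Im\bar f_1f_2)'=\Im z\,|f|^2$ and $\bar f_1f_2\in L^1$, we get $f=0$.

Thus $\tau$ is essentially self-adjoint in the following cases: for all blocks if $\kappa<1$; for all blocks if $\kappa=1$, $|\nu|\le\sqrt3/2$; and for all blocks with $l\ge1$ if $\kappa=1$, $|\nu|<1$.

\emph{Step 2: the block $l=0$ for $\kappa=1$, $|\nu|>\sqrt3/2$.} The equation $\tau f=F$ reads $f'=Bf/t+(-F_2,F_1)$. The eigenvalues $\pm\sqrt{1-\nu^2}$ of $B$ have real parts in $(-1/2,1/2)$. By variation of constants and the Cauchy--Schwarz inequality, each $f\in\D(\tau^*)$ has the form
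\begin{align}
f(t)=t^Bc(f)+O(t^{1/2})\qquad(t\to0).
\end{align}
Every $c\in\C^2$ occurs, as we see by cutting off $t^Bc$. The matrix $t^B$ is real with determinant one. Therefore, with $c=c(f)$ and $d=c(g)$,
\begin{align}\label{eq:bdry}
\langle\tau^*f,g\rangle-\langle f,\tau^*g\rangle=\bar c_1d_2-\bar c_2d_1 .
\end{align}
So $\tau^*$ is not symmetric, which completes the proof of a).

If $|\nu|<1$, then $t^{-1/2}f\in L^2$ means $c(f)\in\C v_+$. This is a self-adjoint boundary condition, because $v_+$ is real. If $|\nu|\ge1$, it means $c(f)=0$. By \eqref{eq:bdry}, any $f$ with $c(f)\ne0$ then provides the vector $\xi$ in b).

\emph{Step 3: potential energy.} To finish b), it suffices to show that
\begin{align}\label{eq:pot}
\||W|^{1/2}\xi\|\le C(\|h\xi\|+\|\xi\|)\qquad\text{for }\xi\in\D(h),
\end{align}
if $\kappa<1$ or $|\nu|<1$. Indeed, $h_\star$ is then the sum of the closures from Step~1, the multiplication operators, and the finitely many extensions from Step~2.

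Let $\kappa=1$ and $|\nu|<1$. On functions $t^\lambda c$, the operator $t\tau$ acts as the matrix
\begin{align}
\begin{pmatrix}\nu&\epsilon+\lambda&-\ell\\ \epsilon-\lambda&\nu&0\\-\ell&0&\nu\end{pmatrix},\qquad\text{with determinant }\nu(\lambda^2-s^2).
\end{align}
For imaginary $\lambda$, we have $|\lambda^2-s^2|\ge c_\nu(1+|\lambda|^2+\ell^2)$, so the inverse is bounded uniformly in $\lambda$ and $l$. The Mellin transform gives $\|t^{-1/2}f\|\le C\|t^{1/2}\tau f\|$ uniformly in $l$. A radial cut-off yields \eqref{eq:pot}.

Let $\kappa<1$ and $h_0=M^-\cdot p$. The eigenvalues of its symbol are $0$ and $\pm2|p|$, so $|\langle\xi,h_0\xi\rangle|\le C(\|h_0\xi\|_{H^{-1/2}}^2+\|\xi\|^2)$. Kato's inequality $|r|^{-1}\le\frac\pi2|p|$ gives
\[
\|W\xi\|_{H^{-1/2}}\le\varepsilon\||W|^{1/2}\xi\|+C_\varepsilon\|\xi\|\qquad\text{for every }\varepsilon>0 .
\]
Insert these bounds and $h_0=h-W$ into $\||W|^{1/2}\xi\|^2\le|\langle\xi,h\xi\rangle|+|\langle\xi,h_0\xi\rangle|$ to obtain \eqref{eq:pot}.
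\end{proof}

\subsection{Criterion for the distinguished extension}\label{sec:crit}

\begin{proof}[Proof of Theorem~\ref{thm:2}b)]
Let $|\gamma|>\sqrt3$. By \eqref{eq:bdry}, there is a $\xi\in\D(h^*)$ with $l=0$, arbitrarily small support and $\Im\langle\xi,h^*\xi\rangle\ne0$. Choose $0\ne b\in C_c^\infty$ such that $U$ is bounded on the support of $\psi=b(R)\xi(r)$. Then $\psi\in\D(\HDC^*)$ and
\[
\Im\langle\psi,\HDC^*\psi\rangle=\|b\|^2\Im\langle\xi,h^*\xi\rangle\neq0 .
\]
So $\HDC^*$ is not symmetric.

Let $|Z|>\sqrt3/2$. The block $l=0$ with $\nu=-Z$ is a partial wave of $\alpha\cdot p_1-Z/|x|$. The same argument applies to $\psi=\xi(x)\otimes b(y)$, with $b$ supported away from the origin and from $\supp\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
a) If $h^*$ is symmetric, so is $H_\gamma^*$ by \eqref{eq:fiber}. The claim follows from Proposition~\ref{prop:rel}a) and Theorem~\ref{thm:2}b).

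b) Let $H_\star$ be the restriction of $H_\gamma^*$ to the vectors satisfying \eqref{eq:crit}. We have to find the self-adjoint operators between $H_\gamma$ and $H_\star$. Every $\psi\in\D(H_\star)$ has $\psi(P)\in\D(h_\star)$ for almost all $P$.

Suppose $h_\star$ is self-adjoint. By the closed graph theorem, \eqref{eq:pot} holds for $h_\star$. Since $M^+\cdot P$ is bounded for $|P|\le N$, we find $H_\star=\int^\oplus(h_\star+M^+\cdot P)\,\mathrm dP$. The resolvents of the fibers are norm continuous in $P$, so $H_\star$ is self-adjoint \cite[Theorem~XIII.85]{RS}. It has no proper self-adjoint restriction, which gives existence and uniqueness.

Otherwise, take $\xi$ from Proposition~\ref{prop:rel}b) and $0\neq b\in C_c^\infty$. Then $b(P)\xi\in\D(H_\star^*)\setminus\D(H_\star)$. But a self-adjoint $\tilde H\subset H_\star$ would give $H_\star^*\subset\tilde H\subset H_\star$.

c) If there were such an extension, the closed graph theorem would give
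\begin{align}\label{eq:false}
\||W|^{1/2}\psi\|\le C(\|H_\gamma\psi\|+\|\psi\|)\qquad\text{for }\psi\in\D_0 .
\end{align}
Let $\tilde H_0=\alpha^{(1)}\cdot p_1-\alpha^{(2)}\cdot p_2$, so that $H_0\tilde H_0=2P\cdot p$. Choose a unit spinor $\xi$ with $\alpha^{(1)}_3\xi=\alpha^{(2)}_3\xi=\xi$, and a scalar $b\in C_c^\infty(\{r\ne0\})$. The vectors $\psi_n=(2n)^{-1}\tilde H_0(e^{inr_3}b\,\xi)\in\D_0$ satisfy
\[
e^{-inr_3}\psi_n\to b\,\xi,\qquad e^{-inr_3}H_\gamma\psi_n\to(P_3+W)b\,\xi
\]
uniformly, with supports in $\supp b$. Thus \eqref{eq:false} holds for the scalar operator $P_3+W$. Inserting $b=e^{-iW(r)R_3}b_1(R)b_2(r)$ with $b_1$ fixed gives $\||W|^{1/2}b_2\|\le C'\|b_2\|$ for all $b_2$. This is false, since $W$ is unbounded.
\end{proof}

\subsection{Tools for the point nucleus}\label{sec:tools}

From now on $\kappa=1$ and $\gamma>0$ is small. In this section and in Lemmas~\ref{lem:Y} and \ref{lem:Z}, $P$ is a parameter with $0.9\le|P|\le1.1$, and all functions lie in $H^1(\R^3_r;\C^{16})$. We always write $f:=H_\gamma v$ and $\jb r:=(1+|r|^2)^{1/2}$. Constants, including those implied by $\lesssim$, do not depend on $\gamma$, $P$, or the parameters $\mu$ and $L$ below. The exponent $N$ is arbitrarily large.

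\subsubsection{Weights and symbols}

Let $\mu$ run through $\{1,2,4,\dots\}$. Take a dyadic partition $\sum_\mu\Delta_\mu(p)^2=1$, with $\Delta_\mu$ real and supported in $\mu/2\le|p|\le2\mu$ (in $|p|\le2$ for $\mu=1$). A \emph{weight} is a family $\omega=(\omega_\mu)$ of positive functions with
\[
\omega_\mu(r)\le C\,\omega_{\mu'}(r')\jb{\mu(r-r')}^C\qquad\text{for }\mu'\in\{\mu/2,\mu,2\mu\}.
\]
We set $\|v\|_\omega^2:=\sum_\mu\|\omega_\mu\Delta_\mu v\|^2$ and usually drop the index $\mu$ on weights. Sums, products and powers of weights are weights. Examples are $\jb r$, $\mu$, and
\begin{align}
\varrho:=(|r|^2+\mu^{-2})^{1/2},\qquad \hbar:=\frac1{\mu\varrho},\qquad w:=\Big(\frac\gamma\varrho\Big)^{1/2},\qquad\zeta:=w\hbar .
\end{align}
Note that $\|v\|_{\mu^s}\asymp\|v\|_{H^s}$ and $\zeta\le w\le(\gamma\mu)^{1/2}$.

Let $S^s$ be the class of matrix Fourier multipliers with $|\partial_P^a\partial_p^bQ|\le C_{ab}\jb p^{s-|b|}$. A \emph{block operator} is a family of multipliers $A_\mu(p)$ such that $A_\mu(\mu\,\cdot)$ is bounded in $C_c^\infty$. For instance, $\mu^{-s}Q\Delta_\mu$ is one if $Q\in S^s$. Its kernel is $O(\mu^3\jb{\mu(r-r')}^{-N})$. For weights $\omega,\omega'$ and a function $b$, Schur's test therefore gives
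\begin{align}\label{eq:E1}
\begin{split}
&\|\omega A_\mu\xi\|\lesssim\|\omega\xi\|,\qquad\|Qv\|_\omega\lesssim\|v\|_{\mu^s\omega},\\
&\|\omega[A_\mu,b]\xi\|\lesssim\|\omega'\xi\|\quad\text{if }\omega|\nabla b|\lesssim\mu\,\omega' .
\end{split}
\end{align}
Let $\chi$ be a fixed function with $\nabla\chi\in C_c^\infty$. For $\mu/\mu'\notin[\frac14,4]$, integration by parts shows that $\Delta_\mu\chi\Delta_{\mu'}$ has a kernel $O((\mu\mu'\jb r\jb{r'})^{-N})$. Hence
\begin{align}\label{eq:E2}
\|\chi v\|_\omega\lesssim\|v\|_{\omega\omega_\chi},\qquad\omega_\chi:=\jb{\mu\operatorname{dist}(r,\supp\chi)}^{-N}+(\mu\jb r)^{-N}.
\end{align}

\subsubsection{The interaction}

Fix a radial Schwartz function $\varphi\ge0$ of integral one, with $\hat\varphi$ supported in the ball of radius $1/10$. For $\lambda>0$, let $\mathsf c_\lambda:=\lambda^3\varphi(\lambda\,\cdot)*|\cdot|^{-1}$. By Newton's theorem,
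\begin{align}\label{eq:newton}
0\le\frac1{|r|}-\mathsf c_\lambda\lesssim\frac{\jb{\lambda r}^{-N}}{|r|},\qquad\mathsf c_\lambda\asymp\frac1{|r|+\lambda^{-1}},\qquad|\nabla\mathsf c_\lambda|\lesssim\frac1{(|r|+\lambda^{-1})^2}.
\end{align}
We write $W_\lambda:=\gamma\mathsf c_\lambda$. Thus $W_\mu\asymp w^2$ and $|\nabla W_\mu|\lesssim\mu w\zeta$.

\begin{lemma}\label{lem:W}
Let $Q\in S^s$.
\begin{enumerate}[a)]
\item For fixed $0<\varepsilon\le1$, we have $\sum_\mu\|\zeta^{-1}\Delta_\mu(W-W_{\varepsilon\mu})v\|^2\lesssim\|v\|_\zeta^2$.
\item $\Delta_\mu QWv=W_\mu\Delta_\mu Qv+\mu^sF_\mu$, with $\sum_\mu\|w^{-1}F_\mu\|^2\lesssim\|v\|_\zeta^2$.
\item $|\langle u,[Q,W]v\rangle|\lesssim\|u\|_{\mu^sw}\|v\|_\zeta+\|u\|_\zeta\|v\|_{\mu^sw}$.
\item Let $s=0$, and let $\Theta\in S^0$ be scalar and equal to $1$ within distance $c\jb p$ of $\supp\nabla_pQ$, for some $c>0$. Then
\[
|\langle u,[Q,W]v\rangle|\lesssim\|\Theta u\|_{w\hbar^{1/2}}\|\Theta v\|_{w\hbar^{1/2}}+\|u\|_\zeta\|v\|_\zeta .
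\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $\mu'\le8\mu$. By the Cauchy--Schwarz inequality, $|\Delta_{\mu'}\zeta_{\mu'}^{-1}\xi|\lesssim\mu'^{3/2}\zeta_{\mu'}^{-1}\|\xi\|$ pointwise. Since $\zeta_\mu^2=\gamma\mu\jb{\mu r}^{-3}$, \eqref{eq:newton} gives
\[
\|\zeta_\mu^{-1}\Delta_\mu(W-W_{\varepsilon\mu})\Delta_{\mu'}\zeta_{\mu'}^{-1}\|\lesssim\frac{\mu'^{3/2}}{(\mu\mu')^{1/2}}\big\||r|^{-1}\jb{\mu r}^{-2}\big\|_{L^2}\lesssim\frac{\mu'}\mu .
\]
For $\mu'>8\mu$, both $\Delta_\mu W_{\varepsilon\mu}\Delta_{\mu'}$ and $\Delta_\mu W_{\varepsilon\mu'}\Delta_{\mu'}$ vanish. Taking adjoints, we get the bound $\mu/\mu'$. Schur's test concludes.

b) We have $\mu^sF_\mu=[\Delta_\mu Q,W_\mu]v+Q\Delta_\mu(W-W_\mu)v$. The first term only involves the frequencies $\mu'\asymp\mu$ of $v$. Apply \eqref{eq:E1} and a).

c) Apply b) to $QWv$, and with $Q=1$ to $Wu$. The main terms $\sum_\mu\langle\Delta_\mu u,W_\mu\Delta_\mu Qv\rangle$ cancel.

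d) By a), the left side equals $|\sum_\mu\langle u,\Delta_\mu^2[Q,W_{\varepsilon\mu}]v\rangle|$ up to $O(\|u\|_\zeta\|v\|_\zeta)$. In momentum space, the kernel of the $\mu$-th term is a multiple of
\[
\Delta_\mu(p)^2\,(Q(p)-Q(p'))\,\hat W_{\varepsilon\mu}(p-p').
\]
For small $\varepsilon$, it vanishes unless $\Theta(p)=\Theta(p')=1$. So we may replace $u,v$ by $\Theta u,\Theta v$, cut off $Q$ to a block operator, and apply \eqref{eq:E1}.
\end{proof}

\subsubsection{Escape functions}

Let $\hat P=P/|P|$. Lemma~\ref{lem:lens} (Appendix~\ref{app:aux}) provides a smooth function $\phi_0$ that vanishes for $|r|\le1$ and equals $\hat P\cdot r$ for large $|r|$. With $k:=\min(1,\hat P\cdot\nabla\phi_0)$, it satisfies
\begin{align}\label{eq:lens}
|\phi_0|/|r|+|\nabla\phi_0|\lesssim k,\qquad k\ge\tfrac18\quad\text{for }|r|\ge6 .
\end{align}
Let $r_0:=\gamma/\delta$. The small constant $\delta\in(0,1)$ will be fixed in Lemma~\ref{lem:Y}, and until then the implied constants do not depend on it. The large constant $L_0\ge1$ is fixed below. We take $\gamma$ so small that $L_0r_0\le1/100$. For $L_0r_0\le L\le1$, put $L_\mu:=L+\mu^{-1}$ and
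\begin{align}
(\phi_\mu,k_\mu):=\begin{cases}\Big(\dfrac{r_0\phi_0(r/r_0)}{L_\mu+\varrho},\,k(r/r_0)\Big)&\text{if }\mu r_0\ge1,\\[2ex]\Big(\dfrac{\hat P\cdot r}{L_\mu+\varrho},\,1\Big)&\text{if }\mu r_0<1 .\end{cases}
\end{align}
Then $\varrho\ge r_0$ on $\supp k_\mu$, and
\begin{align}\label{eq:phi}
P\cdot\nabla\phi_\mu\gtrsim\frac{L_\mu k_\mu}{(L_\mu+\varrho)^2},\qquad\frac{|\phi_\mu|}\varrho+|\nabla\phi_\mu|\lesssim\frac{k_\mu}{L_\mu+\varrho}.
\end{align}
Where the numerator of $\phi_\mu$ is $\hat P\cdot r$, the first bound follows from $(\hat P\cdot r)^2\le\varrho^2$. Elsewhere $|r|\lesssim r_0$, so that $\hat P\cdot\nabla\phi_\mu\ge k_\mu(L_\mu+\varrho-Cr_0)/(L_\mu+\varrho)^2$, and we choose $L_0\ge 2C$.

We define
\begin{align}
\omega_L^2:=\frac{L_\mu(k_\mu+\hbar)}{\mu(L_\mu+\varrho)^2},\qquad\omega_\out:=\omega_1,\qquad\omega_\inn:=\omega_{L_0r_0},
\end{align}
and write $\|\cdot\|_\out$, $\|\cdot\|_\inn$ for the last two norms. These are weights, uniformly in $L$ and $r_0$. Indeed, where $k_\mu<1/8$ we have $\hbar\gtrsim(\mu r_0)^{-1}$, while $|\nabla k_\mu|\lesssim r_0^{-1}$. Moreover $\omega_L\lesssim1$, and
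\begin{align}\label{eq:wo}
\omega_\out^2\gtrsim\frac{1+\varrho^{-1}}{\mu^2\jb r^2},\qquad\omega_\out^2\gtrsim\frac1{\mu\jb r^2}\ \text{ if }|r|\ge\tfrac1{10},\qquad\omega_\inn^2\gtrsim w^2\hbar\ \text{ if }\varrho\ge7r_0 .
\end{align}

\subsubsection{Projections}

Let $\pi_j^\pm:=\frac12(1\pm\alpha^{(j)}\cdot p_j/|p_j|)$. Take a smooth cut-off $\theta_0$ that is $0$ for $\min_j|p_j|\le1/8$ and $1$ for $\min_j|p_j|\ge1/4$. We set
\begin{align}
\begin{split}
&\Pi_\pm:=\theta_0\pi_1^\pm\pi_2^\mp,\qquad\Pi_e:=1-\Pi_+-\Pi_-,\\
&\Lambda:=\tfrac12(|p_1|+|p_2|),\qquad T:=|p_1|-|p_2|=P\cdot p/\Lambda .
\end{split}
\end{align}
Then $\Pi_\pm H_0=\pm T\Pi_\pm$. On $\supp\theta_0$, the functions $T$ and $\Lambda^s$ agree with real symbols in $S^0$ and $S^s$, for which we use the same letters. Since $H_0$ is invertible where $\theta_0\ne1$, we have
\begin{align}\label{eq:E}
\Pi_e=EH_0,\qquad E:=(1-\theta_0)H_0^{-1}+\theta_0\frac{\pi_1^+\pi_2^+-\pi_1^-\pi_2^-}{2\Lambda}\in S^{-1}.
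\end{align}

\begin{lemma}\label{lem:ell}
$\|\Pi_ev\|_{H^{1/2}}\lesssim\|f\|_{H^{-1/2}}+\gamma^{1/2}(\|v\|_\zeta+\|v\|_\out)$.
\end{lemma}

\begin{proof}
By \eqref{eq:E} and Lemma~\ref{lem:W}b),
\[
\Delta_\mu\Pi_ev=\Delta_\mu Ef-W_\mu\Delta_\mu Ev-\mu^{-1}F_\mu .
\]
Multiply by $\mu^{1/2}$ and sum in $\ell^2$. For the last term, use $w^2\le\gamma\mu$. For $\mu\ge2$ we have $\Delta_\mu E=\Delta_\mu E\Pi_e$, so the middle term contributes $O(\gamma\|\Pi_ev\|_{H^{1/2}})$ and can be absorbed. For $\mu=1$ it is $O(\gamma\|v\|_\out)$ by \eqref{eq:wo}.
\end{proof}

\subsection{The commutator estimate}\label{sec:comm}

We call a self-adjoint operator $G$ on $\mathcal H_2$ \emph{admissible} if $G$ and each of its iterated commutators with the components of $x$ and $y$ are bounded, uniformly in $\gamma$. A family $G(P)$ is called admissible if it is so after multiplication by a smooth cut-off in $P$.

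The symbol $\I$ stands for any expression
\begin{align}
\I=\Im\langle f,Gv\rangle+C\|f\|^2
\end{align}
with $G$ admissible and $G,C$ independent of $v$. Sums and positive multiples of such expressions have the same form.

\begin{lemma}\label{lem:Y}
If $\delta$ is fixed small enough, then for $L_0r_0\le L\le1$,
\begin{align}
\|v\|_{\omega_L}^2\le\I+C\frac\gamma L\|v\|_\zeta^2+C\gamma\|v\|_\out^2 .
\end{align}
\end{lemma}

\begin{proof}
Write $\omega=\omega_L$ and $\phi=\phi_\mu$. For each $\mu$ and each sign, let
\[
A=\Lambda^{1/2}\Delta_\mu\Pi_\pm,\qquad A'=\Lambda^{-1/2}\Delta_\mu\Pi_\pm,\qquad z=A'v .
\]
Since $AH_0=\pm(P\cdot p)A'$, we have $\pm(P\cdot p)z=A(f-Wv)$. Therefore
\begin{align}\label{eq:transport}
\frac12\int P\cdot\nabla\phi\,|z|^2\,\mathrm dr=\mp\Im\langle Af,\phi z\rangle\pm\Im\langle AWv,\phi z\rangle .
\end{align}
Sums below run over $\mu$ and both signs. Let $\tilde\Lambda$ be $\Lambda$ times a dyadic cut-off that equals $1$ on $\supp\Delta_\mu$. Then $\tilde\Lambda/\mu$ is a block operator and $A=\tilde\Lambda A'$. By \eqref{eq:E1}, $\sum\mu\|\omega z\|^2\lesssim\|v\|_\omega^2$. From \eqref{eq:phi}, $\mu L_\mu\ge1$, and $\varrho\ge r_0$ on $\supp k_\mu$, we get
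\begin{align}\label{eq:three}
|\nabla\phi|\lesssim\mu\omega,\qquad\frac\gamma\varrho\Big(|\nabla\phi|+\frac{|\phi|}\varrho\Big)\lesssim\delta\mu\omega^2,\qquad\zeta|\phi|\lesssim\Big(\frac\gamma L\Big)^{1/2}\omega .
\end{align}

\emph{The term with $f$.} The operator $G=\sum\mp\frac12(A^*\phi A'+A'^*\phi A)$ is bounded by almost orthogonality. Commutators with $r$ and $R$ differentiate $A$, $A'$ and $\phi$ in $p$ and $P$, which preserves their bounds. So $G$ is admissible. We have $A^*\phi A'-A'^*\phi A=A'^*[\tilde\Lambda,\phi]A'$. By \eqref{eq:E1} and the first bound in \eqref{eq:three}, the terms with $f$ sum to
\[
\Im\langle f,Gv\rangle+O(\|f\|\|v\|_\omega).
\]

\emph{The term with $W$.} We split
\[
AWv=A(W-W_\mu)v+[A,W_\mu]v+W_\mu\tilde\Lambda z .
\]
The first part contributes $O((\gamma/L)^{1/2}\|v\|_\zeta\|v\|_\omega)$, by Lemma~\ref{lem:W}a) and the third bound in \eqref{eq:three}. The second contributes $O(\delta\|v\|_\omega^2)$, by the second bound in \eqref{eq:three} and \eqref{eq:E1} with the weight $\mu\omega\varrho^2$. For the third,
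\[
2|\Im\langle W_\mu\tilde\Lambda z,\phi z\rangle|=|\langle z,[\tilde\Lambda,W_\mu\phi]z\rangle|\lesssim\delta\mu\|\omega z\|^2 ,
\]
because $|\nabla(W_\mu\phi)|\lesssim\delta\mu\omega^2$.

\emph{The left side.} Where $k_\mu<1/8$, we have $\varrho\le7r_0$. Hence \eqref{eq:phi} implies
\[
\omega^2\lesssim\mu^{-1}P\cdot\nabla\phi+\frac{\gamma}{\delta^2L}\,\zeta^2 .
\]
Also $\Delta_\mu v=\Lambda^{1/2}(z_++z_-)+\Delta_\mu\Pi_ev$, where $z_\pm$ are the vectors $z$ for the two signs. Thus
\[
\|v\|_\omega^2\lesssim\sum\int P\cdot\nabla\phi\,|z|^2\,\mathrm dr+\frac\gamma{\delta^2L}\|v\|_\zeta^2+\|\Pi_ev\|^2 .
\]
Insert \eqref{eq:transport} and Lemma~\ref{lem:ell}. Now fix $\delta$ so small that the terms $O(\delta\|v\|_\omega^2)$ are absorbed. Young's inequality gives the claim.
\end{proof}

From here on, constants may depend on $\delta$.

\begin{lemma}\label{lem:Z}
For small $\gamma$, we have $\|v\|_\zeta^2\le\I+C\|v\|_\out^2$.
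\end{lemma}

\begin{proof}
\emph{Step 1: the multiplier.} Let $a=\frac12(r\cdot p+p\cdot r)$, so that $e^{ita}\xi(r)=e^{3t/2}\xi(e^tr)$. The entire function
\begin{align}
\Phi(\lambda):=-\int_0^1(1-t)^2\,\frac{\sin t\lambda}{\sinh(t/2)}\,\mathrm dt
\end{align}
is bounded on horizontal strips. For real $\lambda$, it is real and satisfies
\[
\Im\Phi(\lambda-\tfrac i2)=\int_0^1(1-t)^2\cos t\lambda\,\mathrm dt=\frac{2(\lambda-\sin\lambda)}{\lambda^3}\gtrsim\jb\lambda^{-2}.
\]
We have $W^{1/2}\Phi(a)=\Phi(a-\frac i2)W^{1/2}$. So Lemma~\ref{lem:dil} (Appendix~\ref{app:aux}) gives
\begin{align}\label{eq:pos}
\Im\langle Wg,\Phi(a)g\rangle\gtrsim\|\jb a^{-1}W^{1/2}g\|^2\gtrsim\|g\|_\zeta^2 .
\end{align}
The operator $\Phi(a)$ is bounded on $L^2$, and it changes $|r|$ and $|p|$ by a factor of at most $\exp(1)$. Decomposing into annuli, we see that it is bounded in $\|\cdot\|_\omega$ for $\omega=\mu^s\varrho^{s'}$ and all $s,s'$.

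\emph{Step 2: localization.} Let $\chi(r)$ be smooth, equal to $1$ for $|r|\le1$ and to $0$ for $|r|\ge2$. Let $\theta(p)$ be smooth, equal to $0$ for $|p|\le2$ and to $1$ for $|p|\ge4$. Let $\Pi_\pm^0$ be $\pi_1^\pm\pi_2^\mp$ at $P=0$. Then $\Pi^0=\Pi^0_++\Pi^0_-$ projects onto the kernel of $M^-\cdot p$. Put
\[
J=\theta(\Pi_+^0\Pi_++\Pi_-^0\Pi_-),\qquad K=\frac{P\cdot p}{|p|}(\Pi_+^0-\Pi_-^0),\qquad\Pi'=\theta(1-\Pi^0).
\]
Expanding in $P/|p|$ and using $\Lambda=|p|+O(|p|^{-1})$, we find
\begin{align}\label{eq:J}
J_1:=J-1+\Pi'\in S^{-1},\qquad\Pi'-\Pi_e\in S^{-1},\qquad JH_0-KJ\in S^{-2}.
\end{align}
Let $\tilde v=\chi v$. By \eqref{eq:E2} and \eqref{eq:wo},
\begin{align}\label{eq:loc}
\|\tilde v\|_{H^{-1}}+\|\chi'v\|_{H^{-1/2}}+\gamma^{-1/2}\big(\|\tilde v\|_{w/\mu}+\|v-\tilde v\|_\zeta\big)\lesssim\|v\|_\out
\end{align}
for every fixed $\chi'\in C_c^\infty(\{|r|>1/5\})$. Multiplication by $\chi$ is also bounded in $\|\cdot\|_\zeta$ and $\|\cdot\|_\out$. In particular, $\|H_\gamma\tilde v\|_{H^{-1/2}}\lesssim\|f\|+\|v\|_\out$. Lemma~\ref{lem:ell} for $\tilde v$, together with \eqref{eq:J} and \eqref{eq:loc}, gives
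\begin{align}\label{eq:Piprime}
\|\Pi'\tilde v\|_w\lesssim\gamma^{1/2}\mathcal E_0,\qquad\mathcal E_0:=\|f\|+\|v\|_\out+\|v\|_\zeta .
\end{align}
With $g=J\tilde v$, we have $v=g+\Pi'\tilde v-J_1\tilde v+(v-\tilde v)$. Therefore
\begin{align}\label{eq:vg}
\|v\|_\zeta\le\|g\|_\zeta+C\gamma^{1/2}\mathcal E_0 .
\end{align}

\emph{Step 3: the identity.} We have
\begin{align}\label{eq:virial}
(K+W)g=J\chi f-(JH_0-KJ)\tilde v-[J,W]\tilde v+J[H_0,\chi]v .
\end{align}
We pair this with $\Xi=\Phi(a)g$ and take imaginary parts. The multipliers $K$ and $\Pi^0$ are homogeneous of degree zero, so they commute with $a$. Hence $\Im\langle Kg,\Xi\rangle=0$ and $\Pi^0\Xi=\Xi$. By \eqref{eq:pos}, the left side is $\gtrsim\|g\|_\zeta^2$.

The first term on the right gives $\Im\langle f,Gv\rangle$ with $G=\chi J^*\Phi(a)J\chi$. This $G$ is admissible, because it is smooth in $P$ and localized to $|r|\le2$. The second term is $O(\|\tilde v\|_{H^{-1}}^2)=O(\|v\|_\out^2)$.

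In the third term, $[J,W]=[J_1,W]-[\Pi',W]$. By Lemma~\ref{lem:W}c) and \eqref{eq:loc}, the part with $J_1$ is $O(\gamma^{1/2}\|v\|_\out\|v\|_\zeta)$. Let $\Pi''=\theta(4p)(1-\Pi^0)$, so that $\Pi''\Pi'=\Pi'$ and $\Pi''\Xi=\Pi'\Xi=0$. By Lemma~\ref{lem:W}b) and \eqref{eq:Piprime},
\[
|\langle[\Pi',W]\tilde v,\Xi\rangle|=|\langle\Pi'\tilde v,\Pi''W\Xi\rangle|\lesssim\|\Pi'\tilde v\|_w\|\Xi\|_\zeta\lesssim\gamma^{1/2}\mathcal E_0^2 .
\]

\emph{Step 4: the cut-off term.} Put $n(u)=\|u\|_{H^{-1/2}}+\|H_0u\|_{H^{-1/2}}$. By \eqref{eq:E} and \eqref{eq:J}, $\|u-\theta\Pi^0u\|_{H^{1/2}}\lesssim n(u)$. Differentiating $(M^-\cdot p)\Pi^0=0$ in $p$ gives $\Pi^0M^-\Pi^0=0$. Since $[H_0,\chi]=-iM^-\cdot\nabla\chi$, the operator $\theta\Pi^0[H_0,\chi]\theta\Pi^0$ has order $-1$. Consequently,
\[
|\langle[H_0,\chi]u,u'\rangle|\lesssim n(u)\,n(u').
\]
We apply this to $u=\chi_1v$ and $u'=\chi_1J^*\Xi$, where $\chi_1=1$ near $\supp\nabla\chi$ and $\chi_1$ is supported in $0.9\le|r|\le2.1$. There $W$ is smooth, so $n(u)\lesssim\|f\|+\|v\|_\out$ by \eqref{eq:loc}.

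Both $J^*$ and $H_0J^*$ belong to $S^0$. Such multipliers are smoothing between disjoint supports, and $\Phi(a)$ has finite range in $\log|r|$. Hence, for a suitable $\chi'\in C_c^\infty(\{|r|>1/5\})$,
\[
n(u')\lesssim\|\chi'\tilde v\|_{H^{-1/2}}+\|\tilde v\|_{H^{-1}}\lesssim\|v\|_\out .
\]

Altogether, $\|g\|_\zeta^2\le\I+C\|v\|_\out^2+C\gamma^{1/2}\|v\|_\zeta^2$. With \eqref{eq:vg}, the claim follows for small $\gamma$.
\end{proof}

Lemma~\ref{lem:Y} with $L=1$ gives $\|v\|_\out^2\le\I+C\gamma\|v\|_\zeta^2$. For small $\gamma$, Lemma~\ref{lem:Z} then bounds $\|v\|_\zeta^2$ and $\|v\|_\out^2$ by $\I$. Using Lemma~\ref{lem:Y} once more, with $L=L_0r_0$, we arrive at
\begin{align}\label{eq:closed}
\mathcal E^2:=\|f\|^2+\|v\|_\zeta^2+\|v\|_\out^2+\|v\|_\inn^2\le\I .
\end{align}
We now let $v$ depend on $P$ as well, and integrate all squared norms over $P$.

\begin{lemma}\label{lem:X}
There are $\eta,\gamma_0>0$ with the following property. Let $0<\gamma\le\gamma_0$ and $|e|=1$. Then there is an admissible $G$, with bounds independent of $e$, such that
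\begin{align}\label{eq:key}
\big\|(\jb x^{-1}+\jb y^{-1})v\big\|^2\le\Im\langle H_\gamma v,Gv\rangle+C\|H_\gamma v\|^2
\end{align}
for all Schwartz functions $v$ with total momentum in the ball $|P-e|\le\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq:closed} and the exchange symmetry of $H_\gamma$, it suffices to prove $\|\jb x^{-1}v\|^2\le\I+C\mathcal E^2$.

Choose $0<\varepsilon_1<1/10$, depending only on $\delta$, such that $W_\mu\ge20\varepsilon_1$ wherever $\varrho\le14r_0$. Write $\hat p_1=p_1/|p_1|$, and note that $T=\hat p_1\cdot P+O(|p_1|^{-1})$. With $\eta=\varepsilon_1/4$ and $C_1\ge1$ large, we thus have $|T-\hat p_1\cdot e|\le\varepsilon_1/2$ for $|p_1|\ge C_1$. Let
\[
\mathcal B_t:=\{p_1:\ |p_1|\le tC_1\ \text{ or }\ |\hat p_1\cdot e|\le t\varepsilon_1\}.
\]

\emph{Step 1.} We claim that for scalar $\Theta(p_1)\in S^0$ supported in $\mathcal B_6$,
\begin{align}\label{eq:band}
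\|\Theta v\|_{w\hbar^{1/2}}\lesssim\mathcal E .
\end{align}
The frequencies $\mu\le20C_1$ are covered by \eqref{eq:wo}, and the part $\Pi_ev$ by Lemma~\ref{lem:ell}. For larger $\mu$, let $u=\Delta_\mu\Theta\Pi_\pm v$. By Lemma~\ref{lem:W}b),
\begin{align}\label{eq:scalar}
(\pm T+W_\mu)u=\Delta_\mu\Theta\Pi_\pm f-F_\mu .
\end{align}
Here we may replace $T$ by a real block operator $\tilde T$ with $|\tilde T|\le10\varepsilon_1$. Let $\chi_\mu$ be a smooth function of $\varrho/r_0$ with values in $[0,1]$, equal to $1$ for $\varrho\le7r_0$ and to $0$ for $\varrho\ge14r_0$. Since $|\nabla\chi_\mu|\lesssim\mu\zeta$, we have $\|[\tilde T,\chi_\mu]u\|\lesssim\|\zeta u\|$.

Pair \eqref{eq:scalar} with $\chi_\mu^2u$. On $\supp\chi_\mu$ we have $W_\mu\ge20\varepsilon_1\ge2\|\tilde T\|$, so
\[
\|w\chi_\mu u\|\lesssim\|\Delta_\mu f\|+\|w^{-1}F_\mu\|+\|\zeta u\| .
\]
By \eqref{eq:wo}, $(1-\chi_\mu)w\hbar^{1/2}\lesssim\omega_\inn$. Summing over $\mu$ proves \eqref{eq:band}.

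\emph{Step 2: a partition of unity.} Write $1=q_*+q_0+\sum_{m\ge1}q_m$, a finite sum of real symbols in $S^0$ that depend only on $p_1$, such that:
\begin{itemize}
\item $q_*$ is supported in $|p_1|\le1/8$;
\item $q_0$ vanishes on $\mathcal B_1$ and equals $1$ outside $\mathcal B_2$;
\item $q_m$ is supported in $\mathcal B_2\cap\{|p_1|\ge1/16,\ \hat p_1\cdot e_m\ge1/2\}$ for a unit vector $e_m$.
\end{itemize}
Since $q_*=q_*\Pi_e$, we have $\|q_*v\|\lesssim\mathcal E$. We consider the pairs $(Q,n)=(q_m\pi_1^\pm,\pm e_m)$ and $(Q,n)=(q_0,-e)$. These $Q$ sum to $1-q_*$ and commute with $H_0$. Their derivatives are supported in $\mathcal B_2$.

Split $q_0=Q'+Q''$, where $Q''=q_0\pi_1^{\sgn(p_1\cdot e)}$. On the support of $Q''\Pi_\pm$, we have $\pm T\ge\varepsilon_1/2$. Equation \eqref{eq:scalar} holds with $Q''$ in place of $\Theta$. Pairing it with $u$ and using $W_\mu>0$ gives $\|u\|\lesssim\|\Delta_\mu f\|+\|w^{-1}F_\mu\|$. With Lemma~\ref{lem:ell}, we get
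\begin{align}\label{eq:wrong}
\|Q''v\|\lesssim\mathcal E .
\end{align}
For the other pairs, we put $Q'=Q$. Recall that $\pi_1^\pm(\alpha^{(1)}\cdot n)\pi_1^\pm=\pm(\hat p_1\cdot n)\pi_1^\pm$. Enlarging the cut-offs slightly, we find in each case a symbol $\tilde Q(p_1)\in S^0$ with
\begin{align}\label{eq:vel}
\tilde QQ'=Q',\qquad\tilde Q^*(\alpha^{(1)}\cdot n)\tilde Q\ge\tfrac12\varepsilon_1\tilde Q^*\tilde Q .
\end{align}

\emph{Step 3: the flux through planes.} Let $\varphi_1\ge0$ be a Schwartz function on $\R$ of integral one, with $\hat\varphi_1$ supported in $[-1,1]$. For a large constant $L_1$, put
\[
\Psi(t)=L_1(\varphi_1*\arctan)(t/L_1),\qquad\psi=(\Psi')^{1/2}.
\]
Then $\psi\asymp\jb{t/L_1}^{-1}$ and $|\psi'|\le\psi/L_1$. We evaluate both functions at $t=n\cdot x$. Since $\Psi$ commutes with $W$,
\begin{align}\label{eq:flux}
\tfrac12\langle\psi Qv,(\alpha^{(1)}\cdot n)\psi Qv\rangle=-\Im\langle f,Q\Psi Qv\rangle+\Im\langle[Q,W]v,\Psi Qv\rangle .
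\end{align}
The operator $Q\Psi Q$ is admissible.

The kernel of $\tilde Q$ is $O(|x-x'|^{-3}\jb{x-x'}^{-N})$ off the diagonal, so $\|[\psi,\tilde Q]u\|\le CL_1^{-1}\|\psi u\|$. We fix $L_1$ large. Then \eqref{eq:vel} and \eqref{eq:wrong} show that the left side of \eqref{eq:flux} is at least $c\|\psi Qv\|^2-C\mathcal E^2$.

For the last term of \eqref{eq:flux}, take $\Theta$ equal to $1$ on $\mathcal B_3$ and supported in $\mathcal B_4$. Take $\Theta'$ equal to $1$ on $\mathcal B_5$ and supported in $\mathcal B_6$. The bounded function $\Psi$ shifts $p_1$ and $p$ by at most $1/L_1$. Hence $\Theta\Psi Q=\Theta\Psi Q\Theta'$, and $\Psi$ is bounded in the norms $\|\cdot\|_\zeta$ and $\|\cdot\|_{w\hbar^{1/2}}$. By Lemma~\ref{lem:W}d) and \eqref{eq:band}, that term is $O(\mathcal E^2)$.

Thus $\|\psi Qv\|^2\le\I+C\mathcal E^2$. As $\jb x^{-1}\lesssim\psi$, summing over the pairs $(Q,n)$ finishes the proof.
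\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}a)}\label{sec:nucleus}

\begin{proof}
For $\gamma=0$ and $|Z|<1/2$, the one-particle operators are self-adjoint on $H^1$ by Hardy's inequality and the Kato--Rellich theorem. Their sum is essentially self-adjoint on the algebraic tensor product \cite[Theorem~VIII.33]{RS}. The reflection $(x,y)\mapsto(-x,-y)$ transforms $\HDC$ into minus the operator with couplings $(-Z,-\gamma)$. So we may assume $0<\gamma\le\min(\gamma_0,1)$. By Theorem~\ref{thm:1}a), the closure of $H_\gamma$ is self-adjoint, and we denote it by $H_\gamma$ again.

\emph{Step 1: all scales.} Choose a smooth real partition $\sum_{j\ge0}b_j(P)^2=1$ with $b_0\in C_c^\infty$ and the following properties. For $j\ge1$, there are $\lambda_j\ge1$ and unit vectors $e_j$ such that the functions $b_j(\lambda_j\,\cdot)$ are supported in $|P-e_j|\le\eta$ and bounded in $C_c^\infty$. Each dyadic interval contains a bounded number of the $\lambda_j$. Sums over $j$ below start at $j=1$. Put
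\[
\mathsf m_j:=\lambda_j\big(\jb{\lambda_jx}^{-1}+\jb{\lambda_jy}^{-1}\big),\qquad\mathcal N(u)^2:=\|u\|^2+\sum_j\|\mathsf m_jb_ju\|^2 .
\]
Since $H_\gamma$ is homogeneous of degree $-1$ and commutes with $P$, rescaling \eqref{eq:key} gives
\begin{align}\label{eq:scaled}
\|\mathsf m_jb_ju\|^2\le\lambda_j\Im\langle H_\gamma u,\mathcal G_ju\rangle+C\|b_jH_\gamma u\|^2,\qquad\mathcal G_j=b_jG_jb_j ,
\end{align}
where $G_j$ is the dilate of an admissible operator. This extends from $\D_0$ to $\D(H_\gamma)$ by continuity. We also have
\begin{align}\label{eq:hardy}
\|Uu\|\lesssim\mathcal N(u).
\end{align}
Indeed, at fixed $r$, the variable $x$ is a translate of $R$. Hardy's inequality in momentum space gives
\[
\|b_0\xi\|^2+\sum_j\|(\lambda_j^{-1}+|x|)b_j\xi\|^2\lesssim\||x|\xi\|^2+\||P|^{-1}\xi\|^2\lesssim\||x|\xi\|^2 .
\]
Hence $|\langle\xi,u\rangle|\lesssim\||x|\xi\|\,\mathcal N(u)$, and likewise for $y$.

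\emph{Step 2: the nuclear potential.} Let $U_n:=\mathsf c_n(x)+\mathsf c_n(y)\le U$. We claim that, uniformly in $n$,
\begin{align}\label{eq:nuc}
\sum_j\lambda_j|\Im\langle U_nu,\mathcal G_ju\rangle|\lesssim\mathcal N(u)^2 .
\end{align}
The proof also applies with $G_j=1$. We treat $\mathsf c_n(x)$ and split it as $\mathsf c^\flat+\mathsf c^\sharp$, where $\mathsf c^\flat=\mathsf c_{\min(n,\lambda_j)}$. By \eqref{eq:newton},
\[
|\nabla\mathsf c^\flat|\lesssim\lambda_j^2\jb{\lambda_jx}^{-2},\qquad|\mathsf c^\sharp|\lesssim|x|^{-1}\jb{\lambda_jx}^{-2}.
\]
By admissibility, the norms of $G_j$ and $\mathcal G_j$ between two cubes of side $\lambda_j^{-1}$ in $x$ decay faster than any power of their rescaled distance. By Schur's test, $G_j$ is bounded in the norm $\|\jb{\lambda_jx}^{-1}\cdot\|$, and
\[
\lambda_j|\langle u,[\mathsf c^\flat,\mathcal G_j]u\rangle|\lesssim\|\mathsf m_ju\|^2 .
\]
The function $\mathsf c^\flat$ shifts $P$ by at most $\lambda_j/10$. So we may replace $u$ here by $\sum b_i^2u$, summed over the boundedly many $i\ge0$ whose supports lie that close to $\supp b_j$. The resulting terms sum to $O(\mathcal N(u)^2)$.

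At fixed $r$, the operator $b_j$ is a convolution with a rescaled Schwartz function. Since $|x|^{-1}$ is locally square integrable, $\||x|^{-1}b_j\xi\|\lesssim\lambda_j\|\jb{\lambda_jx}^{-1}\xi\|$. Therefore
\[
\lambda_j|\langle\mathsf c^\sharp u,\mathcal G_ju\rangle|\lesssim\|\lambda_j\jb{\lambda_jx}^{-2}u\|\,\|\mathsf m_jb_ju\| .
\]
As $\sum_j\lambda_j^2\jb{\lambda_jx}^{-4}\lesssim|x|^{-2}$, the claim \eqref{eq:nuc} follows from \eqref{eq:hardy}.

\emph{Step 3: a uniform bound.} Let $g\in\D_0$ and $u=u_n:=(H_\gamma-ZU_n\mp i)^{-1}g$. Then $\|u\|\le\|g\|$. Since $U_n$ and $\nabla U_n$ are bounded, difference quotients in $R$ show that $Pu\in L^2$. In particular, $\mathcal N(u)$ and $D(u)^2:=\sum_j\lambda_j\|b_ju\|^2$ are finite. We have
\begin{align}\label{eq:res}
H_\gamma u=g\pm iu+ZU_nu .
\end{align}
Insert \eqref{eq:res} into the identity $\Im\langle H_\gamma u,b_j^2u\rangle=0$ and use \eqref{eq:nuc} with $G_j=1$. This gives
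\[
D(u)^2\lesssim D(g)^2+|Z|\,\mathcal N(u)^2 .
\]
Next, insert \eqref{eq:res} into \eqref{eq:scaled} and sum over $j$. By \eqref{eq:hardy} and \eqref{eq:nuc},
\[
\mathcal N(u)^2\lesssim\|g\|^2+D(g)^2+D(u)^2+(|Z|+Z^2)\,\mathcal N(u)^2 .
\]
The constants are independent of $\gamma$ and $n$. If $|Z|$ is below an absolute constant, we conclude that
\begin{align}\label{eq:uniform}
\sup_n\|Uu_n\|<\infty .
\end{align}

\emph{Step 4: conclusion.} Each $u_n$ lies in the domain of the closure of $\HDC$. To see this, let $\Gamma_\varepsilon$ be convolution in $R$ with a compactly supported mollifier. It commutes with $H_\gamma$ and preserves $\D_0$. Take $\xi_k\in\D_0$ converging to $u_n$ in the graph norm of $H_\gamma$. In the norm $\|H_\gamma\cdot\|+\|\jb P\,\cdot\|$, we then have $\Gamma_\varepsilon\xi_k\to\Gamma_\varepsilon u_n$ as $k\to\infty$, and $\Gamma_\varepsilon u_n\to u_n$ as $\varepsilon\to0$. This norm dominates $\|U\cdot\|$, by Hardy's inequality in $R$.

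Consequently,
\[
(\overline{\HDC}\mp i)u_n=g-Z(U-U_n)u_n .
\]
The last term is bounded by \eqref{eq:uniform}. It tends to zero weakly, because $(U-U_n)\xi\to0$ for $\xi\in\D_0$ and $\|u_n\|\le\|g\|$. The range of $\overline{\HDC}\mp i$ is a closed subspace, so it contains $g$. As $g\in\D_0$ was arbitrary, both ranges equal $\mathcal H_2$.
\end{proof}

\appendix
\section{Comment on earlier statements}\label{app:comment}

The first main theorem of \cite{OKY} asserts essential self-adjointness on the antisymmetric subspace for $|Z|<\sqrt3/2$ and every $\gamma\ne0$. This cannot hold for $|\gamma|>\sqrt3$. In the proof of Theorem~\ref{thm:2}b), $\xi$ belongs to the block $l=0$ of \eqref{eq:acoustic}. Its two chiralities are equal, its spin singlet part $u$ is even in $r$, and its triplet part $A$ is odd. So the vector $b(R)\xi(r)$ used there is antisymmetric.

Theorem~1c) of \cite{DO}, in the arXiv version of 2018, states that all vectors in the domain of the extension have finite potential energy. By Theorem~\ref{thm:1}c), this needs a correction. The argument in \cite{DO} bounds the potential energy for the relative Hamiltonian, but the resulting bound for the fiber at $P$ is not uniform in $P$. With the cut-off in \eqref{eq:crit}, the statement is correct.

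\section{Auxiliary lemmas}\label{app:aux}

\begin{lemma}\label{lem:lens}
There is a real function $\phi_0$, smooth in $(r,\hat P)$, that vanishes for $|r|\le1$, equals $\hat P\cdot r$ for large $|r|$, and satisfies \eqref{eq:lens}.
\end{lemma}

\begin{proof}
Let $S$ be smooth and odd, with $S=0$ on $[0,2]$, $S'$ nondecreasing on $[0,\infty)$, and $S'=1$ on $[3,\infty)$. Then $|S(t)|\le|t|S'(t)$ and $|S(t)-t|\le3$. Put
\[
t_\pm=\hat P\cdot r\pm\tfrac12|r|,\qquad\phi_1=\tfrac12\big(S(t_+)+S(t_-)\big),\qquad\Sigma=S'(t_+)+S'(t_-).
\]
Then $\phi_1=0$ for $|r|\le1$, and
\[
\hat P\cdot\nabla\phi_1\ge\Sigma/4,\qquad|\phi_1|/|r|+|\nabla\phi_1|\le3\Sigma/2,\qquad|\phi_1-\hat P\cdot r|\le3 .
\]
Moreover, $\Sigma\ge1$ for $|r|\ge6$. Take $\phi_0=\chi_0\phi_1+(1-\chi_0)\hat P\cdot r$, where $\chi_0\in C_c^\infty$ has values in $[0,1]$, equals $1$ for $|r|\le6$, and satisfies $|\nabla\chi_0|\le1/24$.
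\end{proof}

\begin{lemma}\label{lem:dil}
For $g\in H^1(\R^3)$, we have $\|g\|_\zeta\lesssim\|\jb a^{-1}W^{1/2}g\|$.
\end{lemma}

\begin{proof}
Let $\xi=(a+i)^{-1}W^{1/2}g$. Then, for a constant $c$,
\[
\gamma^{1/2}g=|r|^{1/2}(a+i)\xi=p\cdot(r|r|^{1/2}\xi)+c|r|^{1/2}\xi .
\]
Since $\zeta=\gamma^{1/2}\mu^{-1}\varrho^{-3/2}\le\gamma^{1/2}\varrho^{-1/2}$, it suffices to prove
\[
\sum_\mu\|\varrho^{-s}A_\mu|r|^s\xi\|^2\lesssim\|\xi\|^2\qquad\text{for }s\in\{\tfrac12,\tfrac32\},\quad A_\mu\in\{\Delta_\mu,\ \mu^{-1}p_j\Delta_\mu\}.
\]
With $\vartheta_\mu=(|r|/\varrho)^s$, we write
\[
\varrho^{-s}A_\mu|r|^s\xi=A_\mu\xi-A_\mu(1-\vartheta_\mu)\xi+\varrho^{-s}[A_\mu,\varrho^s]\vartheta_\mu\xi .
\]
The first term is square summable by Plancherel's theorem.

Let $d_\mu=\min(1,\mu|r|)^{1/2}$. Then $\vartheta_\mu\le d_\mu$ and $1-\vartheta_\mu\lesssim\hbar$. On $|r|<1/\mu$, the bound $\|A_\mu\|_{L^1\to L^2}\lesssim\mu^{3/2}$ and the Cauchy--Schwarz inequality apply, and give $\|A_\mu\xi'\|\lesssim\|d_\mu\xi'\|$ for all $\xi'$. Together with \eqref{eq:E1}, this bounds the other two terms by $C\|d_\mu\hbar\,\xi\|$. Finally, $\sum_\mu d_\mu^2\hbar^2\lesssim1$ pointwise.
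\end{proof}

\end{document}
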